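\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\frp}{{\mathfrak p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\sbar}{\overline{s}}

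\title{Tensor products with elliptic curves over totally real fields are automorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an elliptic curve over a totally real field is modular, and that its tensor product with any polarizable cuspidal representation of $\GL_n$ of strictly dominant weight is automorphic.
\end{abstract}

\section{Introduction}

This paper is devoted to the following result.

\begin{theorem}\label{thm_main}
Let $L$ be a totally real or CM field, and let $E$ be an elliptic curve over its maximal totally real subfield $F$. Let $\pi$ be a cuspidal, regular algebraic, polarizable automorphic representation of $\GL_n(\bbA_L)$ of strictly dominant weight. Then there is a regular algebraic automorphic representation $E\boxtimes\pi$ of $\GL_{2n}(\bbA_L)$ such that
\[ r_\iota(E\boxtimes \pi)\cong H^1(E_{\overline F},\overline\bbQ_p)|_{G_L}\otimes r_\iota(\pi) \]
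for every prime $p$ and isomorphism $\iota:\overline\bbQ_p\to\bbC$. It is cuspidal if $E$ has no complex multiplication.
\end{theorem}

Here $r_\iota$ denotes the associated Galois representation, and polarizable means essentially (conjugate) self-dual, as in \cite{BLGGT}. The weight of $\pi$ is strictly dominant when no two Hodge--Tate weights of $r_\iota(\pi)$ at the same embedding are consecutive integers. This is exactly the condition for the tensor product to be regular. Nothing is assumed about ramification, ordinarity or images of Galois representations.

For the trivial character of $\GL_1$, the theorem says that $E$ is modular. It therefore contains Thorne's theorem \cite{Tho19}, which is the case where in addition $L$ lies in a cyclotomic $\bbZ_p$-extension of $\bbQ$. Once $E$ is known to be modular, Theorem \ref{thm_main} follows from a statement about Hilbert modular forms of any weight.

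\begin{theorem}\label{thm_tensor}
Let $L$ and $F$ be as above. Let $f$ be a cuspidal, regular algebraic, non-CM automorphic representation of $\GL_2(\bbA_F)$, and let $\pi$ be a cuspidal, regular algebraic, polarizable automorphic representation of $\GL_n(\bbA_L)$. Suppose that $r_\iota(f)|_{G_L}\otimes r_\iota(\pi)$ has distinct Hodge--Tate weights at each embedding. Then it is associated to a cuspidal automorphic representation of $\GL_{2n}(\bbA_L)$.
\end{theorem}

One consequence is that the triple product $L(E\times\pi\times\pi',s)$ is a Rankin--Selberg $L$-function, for an arbitrary cuspidal representation $\pi'$ of any $\GL_m(\bbA_L)$. Another, using \cite{NTH} and induction on $t$, is that $\Sym^m H^1(E)\otimes r_\iota(f_1)\otimes\dots\otimes r_\iota(f_t)$ is automorphic whenever it is regular, if $E$ and the Hilbert forms $f_i$ are non-CM.

Modularity over $\bbQ$ was proved in \cite{Wil95}, \cite{TW95}, \cite{BCDT}. It was extended to totally real fields of degrees 2 and 3, and to those of degree 4 not containing $\sqrt5$, in \cite{FLHS}, \cite{DNS}, \cite{Box}. Further abelian fields and towers are treated in \cite{Yos19}, \cite{Yos22}, \cite{Zha22}. Building on \cite{CN}, the preprint \cite{OAI} proves modularity over imaginary quadratic fields by a new prime switch. That switch works equally well over totally real fields (Proposition \ref{prop_modular}), and the credit for this step belongs to \cite{OAI}.

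The main content of our theorems is the case $n\geq4$. The transfer from $\GL_2\times\GL_n$ to $\GL_{2n}$ is due to Ramakrishnan \cite{Ram00} for $n=2$ and to Kim and Shahidi \cite{KS02} for $n=3$. For general $n$, the methods of \cite{BLGGT} give potential automorphy. Arias-de-Reyna and Dieulefait \cite{AD} prove automorphy over $\bbQ$ when $f$ has level one, under an irreducibility hypothesis; this excludes every elliptic curve. As far as we know, Theorem \ref{thm_main} is new for $n\geq4$ even when $F=\bbQ$.

Like \cite{Die12} and \cite{AD}, we link $f$ to a CM form by a chain of congruences. Those papers reduce to spaces of small level which can be computed, and this is not possible over a general field. We show instead that certain Hecke algebras have connected spectrum (Proposition \ref{prop_connected}; compare Mazur \cite[Proposition II.10.6]{Maz77} for prime level over $\bbQ$). The resulting chain involves primes which we do not control. We keep the residual images large using the good dihedral primes of Khare and Wintenberger \cite{KW1}. We then need a lifting theorem valid at every prime, with $\overline r_\iota(\pi)$ possibly reducible (Theorem \ref{thm_lifting}). It is modelled on the symmetric power lifting theorem of Newton and Thorne \cite{NT21}.

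We do not prove modularity over arbitrary number fields. Nor can we remove the regularity condition, or replace $H^1(E)$ in Theorem \ref{thm_main} by its higher symmetric powers.

\section{The proof}

We write $G_K$ for the absolute Galois group of $K$ and $\epsilon$ for the $p$-adic cyclotomic character. A bar denotes semisimplified reduction. A \emph{weight two form} is a Hilbert newform $f$ of parallel weight 2 and trivial central character, so that $\rho_f=r_\iota(f)$ has determinant $\epsilon^{-1}$. We say that a pair $(f,\pi)$ is \emph{automorphic} if the conclusion of Theorem \ref{thm_tensor} holds for it; this does not depend on $p$ or $\iota$. We use local--global compatibility and purity at all finite places \cite{Car12}, \cite{Car14}.

A \emph{base change} replaces $F$ by a soluble totally real extension $F'$, and $L$ by $LF'$. One can prescribe the completions of $F'$ at finitely many places, and make $F'$ linearly disjoint from a given finite extension \cite[Lemma 4.1.2]{CHT}. Automorphy can be checked after any soluble CM or totally real extension over which the representation stays irreducible \cite[Lemma 2.2.2]{BLGGT}. When residual representations are in use, our base changes are linearly disjoint from the field cut out by them and by $\zeta_p$.

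We need the following known results.

\begin{theorem}\label{thm_known}
Let $F$ be totally real and let $L/F$ be a CM quadratic extension.
\begin{enumerate}
\item Let $p\geq2(m+1)$, with $\zeta_p\notin L$. Let $r,r'$ be $m$-dimensional polarized representations of $G_L$, unramified almost everywhere, and regular and potentially diagonalizable above $p$. Suppose that their reductions are isomorphic as polarized representations, and irreducible on $G_{L(\zeta_p)}$. Then $r$ is automorphic if and only if $r'$ is.
\item Let $r$ be as in 1, and automorphic. Suppose that $L/F$ is unramified at finite places. Let $T$ be a finite set of places of $F$, split in $L$, containing those above $p$ and those where $r$ ramifies. At one place of $L$ above each $v\in T$ choose a local lift $r_v$ of $\overline r$, regular and potentially diagonalizable if $v|p$. Then $\overline r$ has an automorphic lift with the same multiplier, unramified outside $T$, which lies on the same local component as $r_v$ for each $v\in T$.
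\item Let $p\neq2,5$, and let $\rb:G_F\to\GL_2(\overline\bbF_p)$ be modular and irreducible on $G_{F(\zeta_p)}$. Fix a lift of $\det\rb$ which is $\epsilon^{-1}$ times a character of finite order. Every lift of $\rb$ with this determinant which is unramified almost everywhere, and potentially semistable with Hodge--Tate weights $\{0,1\}$, is modular. Given local lifts of this kind at a finite set of places containing the $p$-adic and the ramified ones, there is a modular lift, unramified elsewhere, with the same inertial types and monodromy, and potentially ordinary at the same $p$-adic places.
\item If $\pi$ is cuspidal, regular algebraic and polarizable, then $r_\iota(\pi)$ is irreducible for a set of $p$ of positive density. For a regular compatible system over $L$ and all $p$ in a set of density one, the irreducible $p$-adic members have reduction irreducible on $G_{L(\zeta_p)}$.
\item If $\Pi$ is cuspidal, regular algebraic and conjugate self-dual over $L$, and $r_\iota(\Pi)$ is irreducible on $G_{L(\zeta_{p^\infty})}$, then $H^1_f(F,\ad r_\iota(\Pi))=0$.
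\end{enumerate}
\end{theorem}

\begin{proof}
Parts 1 and 2 are \cite[Theorems 4.2.1, 4.4.1]{BLGGT}. For part 3 see \cite[Th\'eor\`eme 3.2.2]{BD} and \cite[Theorem 2]{FLHS}. Part 4 is \cite{PT} and \cite[Proposition 5.3.2]{BLGGT}. Part 5 is the main theorem of \cite{Tho22}.
\end{proof}

Fontaine--Laffaille representations and ordinary crystalline representations are potentially diagonalizable, and this property is preserved by restriction and tensor product \cite[\S1.4]{BLGGT}.

\begin{proposition}\label{prop_modular}
Every elliptic curve $E$ over a totally real field $F$ is modular.
\end{proposition}

\begin{proof}
We follow \cite{OAI}. We may assume that $E:y^2=h(x)$ has no CM. Choose $p\geq7$ such that the image of $G_F$ on $E[p]$ contains $\SL_2(\bbF_p)$. Put $N=3p$ and $K=F(\zeta_N)$, with maximal totally real subfield $K^+$.

For $t$ in an open subset of the affine line, let $B_t$ be the twist $h(t)y^2=h(x)$, let $R=(t,1)$, and let $\varphi$ be the function on $B_t$ with
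\[ \operatorname{div}\varphi=(NR)-(-NR)-N(R)+N(-R),\qquad \varphi(0)=1. \]
The curve $C_t:Y^N=\varphi$ has an action of $\mu_N=\langle u\rangle$, inverted by the involution $w(Z,Y)=(-Z,Y^{-1})$. By \cite[\S\S3--4]{OAI}, $H^1(C_t,\bbZ)$ is free of rank two over $\bbZ[\mu_N]$, and in a suitable basis the geometric monodromy group contains
\[ \begin{pmatrix}1&\pm\delta\\0&1\end{pmatrix},\quad\begin{pmatrix}1&0\\\pm\delta&1\end{pmatrix},\qquad\delta=2-u-u^{-1}. \]
Let $V_\theta$ be the part of $H^1(C_t)$ belonging to a character $\theta$ of $\mu_N$. It is a compatible system of rank two over $K$, and $V_1=H^1(B_t)$. By freeness, $\overline V_\theta$ depends only on $\overline\theta$. If $\overline\theta\neq1$, then $\overline\theta(\delta)\neq0$, so the geometric monodromy of $\overline V_\theta$ is absolutely irreducible. By Hilbert irreducibility we can choose $t\in F$ such that all these $\overline V_\theta$, in characteristics 3, 5 and $p$, are absolutely irreducible on $G_{K(\zeta_5)}$.

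For $\theta\neq1$, the system $V_\theta$ extends to $G_{K^+}$ as $W_\theta=(V_\theta\oplus V_{\theta^{-1}})^w$. This comes from a factor with real multiplication of the Jacobian of $C_t/w$. Let $\eta$ and $\psi$ have orders 3 and $p$. Then $W_\eta$ comes from an elliptic curve, which is modular by \cite[Theorem 3]{FLHS} applied at 5. We have congruences
\[ W_\eta\equiv W_{\eta\psi}\bmod p,\qquad W_{\eta\psi}\equiv W_\psi\bmod 3,\qquad W_\psi\equiv H^1(B_t)\bmod p \]
between absolutely irreducible representations of $G_K$. They therefore hold over $K^+$ up to quadratic twist. Three applications of Theorem \ref{thm_known}(3) show that $B_t$ is modular over $K^+$. Twisting and soluble descent finish the proof.
\end{proof}

If $E$ has CM, then $H^1(E)|_{G_L}$ is a sum of two characters or is induced from one, and Theorem \ref{thm_main} follows from \cite{AC}. By Proposition \ref{prop_modular}, it therefore remains to prove Theorem \ref{thm_tensor}. We call a representation \emph{strongly irreducible} if it is irreducible on every open subgroup.

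\begin{lemma}\label{lem_irred}
In the situation of Theorem \ref{thm_tensor}, $\rho_f\otimes r_\iota(\pi)$ is irreducible on every open subgroup of $G_L$ on which $s=r_\iota(\pi)$ is irreducible.
\end{lemma}

\begin{proof}
Let $H$ be the Zariski closure of $(\rho_f,s)(G_L)$. Since $f$ is non-CM, some simple factor of the Lie algebra of $H$ maps isomorphically to $\mathfrak{sl}_2$. If it acted non-trivially on $s$, then $\ad^0\rho_f$ would occur in $\ad s$ on an open subgroup. The difference of the Hodge--Tate weights of $\rho_f$ would then be a difference of two weights of $s$, contrary to regularity. So $H$ contains $\SL_2\times1$, and the lemma follows.
\end{proof}

By Theorem \ref{thm_known}(4) and soluble descent, we may assume from now on that $L/F$ is a CM quadratic extension. Here is the lifting theorem.

\begin{theorem}\label{thm_lifting}
Let $p$ be any prime. Let $\pi$ be as in Theorem \ref{thm_main}, with $s=r_\iota(\pi)$ strongly irreducible. Let $f,f'$ be weight two forms over $F$, with $p$-adic representations $\rho,\rho'$. Assume the following.
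\begin{enumerate}
\item[(a)] We have $\rb\cong\rb'$, and $\rb(\ker\sbar)$ contains a conjugate of $\SL_2(\bbF_q)$ for some power $q>40n^2$ of $p$.
\item[(b)] There is $\sigma_0\in G_L$ such that $\rb(\sigma_0)=1$ and $\sbar(\sigma_0)$ has $n$ distinct eigenvalues.
\item[(c)] The forms $f,f'$ are twists of Steinberg at the same places, which include the places above $p$ if $p=2$. They are potentially ordinary at the same places above $p$.
\end{enumerate}
If $(f',\pi)$ is automorphic, then so is $(f,\pi)$.
\end{theorem}

\begin{proof}
The plan is to join $\rho'$ to a twist of $\rho$ by an irreducible family, and to show that $\rho'\otimes s$ is a smooth point of a patched space in rank $2n$.

\medskip\noindent\emph{Step 1: reductions.}
Twist $\pi$ so that $s^c\cong s^\vee\epsilon^{2-2n}$; this preserves (a) and (b). Then $r=\rho\otimes s$ and $r'=\rho'\otimes s$ are conjugate self-dual with multiplier $\epsilon^{1-2n}$. They are strongly irreducible by Lemma \ref{lem_irred}, and so remain irreducible on $G_{L(\zeta_{p^\infty})}$.

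After a base change, $[F:\bbQ]$ is even and $L/F$ is unramified at finite places. We can also arrange the following at each place $v$ which divides $p$ or at which one of $\rho,\rho',s$ ramifies. The place splits in $L$, $\rb|_{G_{F_v}}$ is trivial, and $s$ is semistable. Moreover $\rho$ and $\rho'$ are both unramified, or both Steinberg extensions of $\epsilon^{-1}$ by $1$, or both crystalline and ordinary, or both crystalline and non-ordinary.

Let $S$ be a finite set containing these places, the infinite places, and a prime-to-$p$ place split in $L$. Take it so large that the ring of $S$-integers has class number one, and let $\cU$ be the group of $S$-units. Let $\cO$ be a sufficiently large $p$-adic coefficient ring, with residue field $\bbF$.

For each $v\in S$, both $\rho$ and $\rho'$ are points of an $\cO$-flat, geometrically integral quotient $R_v$ of the lifting ring of $\rb|_{G_{F_v}}$ with determinant $\epsilon^{-1}$. For $v|p$, the points of $R_v[1/p]$ are semistable with weights $\{0,1\}$. See \cite[\S\S2.5--2.6]{Kis09a}, \cite{Gee06} and \cite[\S3]{KW2}. The ring $R^{\mathrm{loc}}=\widehat\bigotimes_{v\in S}R_v$ is an $\cO$-flat domain.

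\medskip\noindent\emph{Step 2: auxiliary places.}
Put $F_\infty=L(\mu_{p^\infty},\cU^{1/p^\infty})$ and $N=G_{F_\infty}\cap\ker\sbar$. The group $N$ is normal in $G_F$. As $\SL_2(\bbF_q)$ is perfect, $\rb(N)$ contains a conjugate of it. Replace $\sigma_0$ by its prime-to-$p$ component. Since $F_\infty/L(\zeta_p)$ is a pro-$p$ extension, we then have $\sigma_0\in G_{F_\infty}$.

Call a class $\phi\in H^1(G_{F,S},\ad\rb(1))$ \emph{scalar} if it comes from the scalar matrices. We claim that if $\phi$ is not scalar, then there is $\sigma\in G_{F_\infty}$ such that $\overline r(\sigma)$ has distinct eigenvalues and $\phi$ is non-trivial on $\langle\sigma\rangle$.

By inflation--restriction, $\phi|_N\neq0$. It defines a non-trivial first-order deformation of the absolutely irreducible representation $\rb|_N$. Such deformations are determined by their traces, so the function $\tau(h)=\tr(\phi(h)\rb(h))$ is not identically zero on $N$. It is a matrix coefficient of a four-dimensional representation, so its translates span a space of dimension at most 16. A basis made of translates has no common zero. Hence $\tau\neq0$ on a subset of $N$ of Haar measure at least $1/16$.

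On the other hand, $\overline r(\sigma_0h)=\rb(h)\otimes\sbar(\sigma_0)$ has distinct eigenvalues unless the ratio of the eigenvalues of $\rb(h)$ takes one of at most $n^2$ values. The projective image of $N$ is $\PSL_2(\bbF_{q'})$ or $\PGL_2(\bbF_{q'})$ with $q'\geq q$, so each value is taken on a set of measure at most $2/(q-1)$. As $2n^2/(q-1)<1/16$, we can find $h\in N$ with $\tau(h)\neq0$ such that $\sigma=\sigma_0h$ has distinct eigenvalues under $\overline r$. Now $\sigma_0$ acts trivially on $\ad\rb(1)$ and has order prime to $p$, so $\phi(\sigma_0)=0$. Thus $\tr(\phi(\sigma)\rb(\sigma))=\tau(h)\neq0$, and $\phi(\sigma)\notin(\sigma-1)\ad\rb$. This proves the claim.

By the Chebotarev density theorem, there are an integer $d$ and sets $Q_j$ $(j\geq1)$ of $d$ places outside $S$ with the following properties. Each $w\in Q_j$ splits completely in $L(\mu_{p^j},\cU^{1/p^j})$. The matrix $\overline r(\mathrm{Frob}_w)$ has distinct eigenvalues, of which we fix an ordering. Every class in $H^1(G_{F,S},\ad\rb(1))$ which is trivial at $Q_j$ is scalar.

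Consider the maximal pro-$p$ extension, unramified outside $S\cup Q_j$, of the field cut out over $L$ by $\rb$ and $\sbar$. Let $\Gamma_j$ be its Galois group over $F$. The number of generators of $\Gamma_j$ is bounded. After passing to a subsequence, each quotient of $\Gamma_j$ by a fixed term of the Frattini series of its pro-$p$ subgroup is eventually constant. We can make these identifications compatible with one another, with the decomposition groups at $S$, with generators of the tame groups at $Q_j$, and with the quotient unramified at $Q_j$. Let $\Gamma$ be the inverse limit of these finite groups. (Such patched Galois groups are also used in \cite{DT}.) A representation of $\Gamma$ over a finite ring is a representation of $\Gamma_j$ for all large $j$. In $\Gamma$, Frobenius and inertia commute at each of the $d$ auxiliary places.

\medskip\noindent\emph{Step 3: a family in rank two.}
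Consider tuples $(\rho_A,(\alpha_v)_{v\in S})$, where $\rho_A:\Gamma\to\GL_2(A)$ lifts $\rb$, the matrices $\alpha_v\in\GL_2(A)$ lift the identity, and $\alpha_v^{-1}\rho_A|_{G_{F_v}}\alpha_v$ is a point of $R_v$. We do not fix the global determinant. Let $R'$ be the ring representing this functor. We claim that $R'$ is formally smooth over $R^{\mathrm{loc}}$.

Let $A'\to A$ be a surjection of finite local $\cO$-algebras with kernel $\bbF$. Suppose given a tuple over $A$, and lifts to $A'$ of its local points. We work with $\Gamma_j$ for large $j$. The maximal abelian extension of $F$ unramified outside $Q_j$ and split at $S$ has Galois group $(\prod_{w\in Q_j}k(w)^\times)/\cU$. Modulo $p^j$-th powers this is $(\bbZ/p^j\bbZ)^d$, by the choice of $Q_j$. So $\epsilon\det\rho_A$ lifts to a global character $\chi'$ over $A'$ which is trivial at $S$. At $w\in Q_j$, the representation $\rho_A$ is a sum of two tame characters. We lift these to $A'$ so that their product is $\epsilon^{-1}\chi'$.

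The obstruction to a global lift with all these local restrictions is a class $o$ in the second cohomology of $\ad\rb$ relative to $S\cup Q_j$. By Poitou--Tate duality, it is a linear form on $H^1(G_{F,S\cup Q_j},\ad\rb(1))$. We are free to alter the lifts at $Q_j$, so we need only show that $o$ kills the classes which are trivial at $Q_j$. These classes are unramified at $Q_j$, hence scalar. The pairing of $o$ with a scalar class depends only on $\tr o$. This is the obstruction to lifting the determinant, and it vanishes because $\chi'$ exists. The claim follows, and so $R'$ is an $\cO$-flat domain.

Let $X\subset\Spec R'$ be the locus where the determinant is $\epsilon^{-1}$. Let $D$ be the $d$-dimensional formal torus of residually trivial characters of $\Gamma$ which are trivial at $S$. The twisting map $X\widehat\times D\to\Spec R'$ is the pullback of the squaring map of $D$. So it is a torsor under $D[2]$. Consequently the components of $X$ are generically of characteristic zero, and are permuted transitively by twisting by $D[2](\cO)$. (This device at $p=2$ is from \cite{KW2}, \cite{Kis09b}.) There are therefore a component $Z$ of $X$ and a character $\chi\in D[2](\cO)$ such that $Z$ contains both $\rho'$ and $\rho\otimes\chi$.

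\medskip\noindent\emph{Step 4: patching in rank $2n$.}
Let $\Gamma_L\subset\Gamma$ be the subgroup of index two corresponding to $L$. Consider the conjugate self-dual pseudodeformations of $\overline r$ to $\Gamma_L$ which are semistable above $p$, with weights in a fixed large interval, in the sense of \cite{WWE} and \cite[\S2]{NT23}. They are represented by a complete Noetherian local ring $P$. Tensoring with $s$ defines a map $Z\to\Spec P$.

At each auxiliary place (where we choose one of the two places of $L$), the universal pseudodeformation is a sum of $2n$ ordered characters, by Hensel's lemma. Restricting these to inertia makes $P$ an algebra over $S_\infty=\cO[\![\bbZ_p^{2nd}]\!]$. Let $\mathfrak a\subset S_\infty$ be the augmentation ideal, and let $x,x'\in\Spec P$ be the points given by $r,r'$.

The tangent space of $\Spec P[1/p]$ at $x'$ has dimension at most $2nd$. Indeed, as $r'$ is irreducible, a tangent vector is a conjugate self-dual first-order deformation of $r'$. It is semistable above $p$ by \cite{Liu07}. If it is trivial on $S_\infty$, then it is unramified at the auxiliary places, and so defines a class in $H^1_g(F,\ad r')$. This group equals $H^1_f(F,\ad r')$ by purity, and it vanishes by Theorem \ref{thm_known}(5).

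Let $G$ be the totally definite unitary group in $2n$ variables for $L/F$ which is quasi-split at all finite places. By \cite{Lab11}, $r'$ arises from an automorphic form on $G$. We take its level to be sufficiently small, Iwahori above $p$, and hyperspecial at inert places and outside $S$. Let $M_0$ be the module of $\cO$-valued forms of this weight and level, localized at $\overline r$.

Adding Taylor--Wiles level structure at $Q_j$, and localizing at the chosen ordering of the Frobenius eigenvalues, gives a module $M_j$. It is free over $\cO[(\bbZ/p^j\bbZ)^{2nd}]$, with coinvariants $M_0$. These standard facts use only the distinctness of the eigenvalues; compare \cite[\S2]{NT21}, where $p=2$ and reducible $\overline r$ are allowed. The Hecke algebra of $M_j$ is reduced and $\cO$-flat, and carries a pseudodeformation of the type classified by $P$. Its inertial characters at $Q_j$ are the diamond operators. Passing to a further subsequence, we obtain a $P$-module $M_\infty$, finite free over $S_\infty$, with $M_\infty/\mathfrak aM_\infty=M_0$.

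The support of $M_\infty[1/p]$ contains $x'$ and has pure dimension $2nd$. By the bound on the tangent space, $P$ is regular at $x'$, and the support contains the unique component through $x'$. It therefore contains the image of $Z$, and in particular the point $r\otimes\chi$.

The character $\chi$ is a limit of characters $\chi_j$ of $G_F$ with $\chi_j^2=1$, residually trivial, trivial at $S$ and unramified outside $Q_j$. The formula $z/z^c\mapsto\chi_j(N_{L/F}z)$ defines an automorphic character of the norm one torus. Multiplication by its composite with $\det$ preserves $M_j$, and twists the pseudodeformation by $\chi_j$. So the support of $M_\infty$ is stable under twisting by $\chi$, and contains $x$.

Finally $x$ lies over $\mathfrak a$, so it is in the support of $M_0$. Thus $r$ arises from a form on $G$. Its base change to $\GL_{2n}(\bbA_L)$ \cite{Lab11} is cuspidal, because $r$ is irreducible.
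\end{proof}

The next proposition supplies the congruences to which we apply Theorem \ref{thm_lifting}. We write $q_w$ for the size of the residue field at a place $w$.

\begin{proposition}\label{prop_connected}
Let $S$ be a finite set of finite places of $F$, with $|S|+[F:\bbQ]$ even, and fix a finite place $\frp\notin S$. There is a finite set $\cK$ of quadratic extensions of $F$, including all those unramified outside $S\cup\infty$, with the following property.

Let $w_1,w_2\notin S\cup\{\frp\}$ be distinct finite places, with $w_1$ split in every field in $\cK$. For $i=1,2$, let $\xi_i$ be a character of $\bbF_{q_{w_i}^2}^\times$ whose order is an odd prime dividing $q_{w_i}+1$. Let $\cF$ be the set of weight two forms which are unramified twists of Steinberg at $S$, supercuspidal of inertial type $\xi_i\oplus\xi_i^{-1}$ at $w_i$, and unramified elsewhere. Then any two members of $\cF$ are joined by a chain in $\cF$, in which consecutive members are congruent modulo some prime.
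\end{proposition}

\begin{proof}
Consider elements $\gamma$ generating a CM quadratic extension of $F$, such that $\tr(\gamma)^2/N(\gamma)\in\frp^{-2}$ and $N(\gamma)$ generates the square of an ideal. Only finitely many fields $F(\gamma)$ arise. Indeed, if $\tr\gamma\neq0$ then the field is determined by $\tr(\gamma)^2/N(\gamma)$, all of whose conjugates lie in $[0,4]$. If $\tr\gamma=0$ then it is unramified outside $2\infty$. Let $\cK$ consist of these fields and those unramified outside $S\cup\infty$.

Let $B$ be the totally definite quaternion algebra ramified at $S\cup\{w_1,w_2\}$. No field in $\cK$ embeds in $B$. Let $U$ be the unit group of the profinite completion of a maximal order, and regard $\xi=\xi_1\xi_2$ as a character of $U$. Let $K\subset\bbC$ be a CM number field containing the values of $\xi$ and the Hecke eigenvalues of the members of $\cF$. Let $M$ be the module of functions
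\[ \varphi:B^\times\backslash(B\otimes\bbA_F^\infty)^\times/(\bbA_F^\infty)^\times\to\cO_K,\qquad\varphi(gu)=\xi(u)\varphi(g)\quad(u\in U). \]
By the Jacquet--Langlands correspondence, the systems of Hecke eigenvalues in $M$ are those of $\cF$. Let $\bbT$ be the $\cO_K$-algebra generated by the operators $T_v$ for $v\notin S\cup\{w_1,w_2\}$. Then $\Spec\bbT$ is a union of copies of $\Spec\cO_K$, indexed by $\cF$, and two copies meet only if the forms are congruent. So it suffices to show that every idempotent $e\in\bbT$ is $0$ or $1$.

Let $Y=B^\times\backslash(B\otimes\bbA_F^\infty)^\times/(\bbA_F^\infty)^\times U$. Suppose that a point of $Y$ had a non-trivial stabilizer, or that two of its $q_\frp+1$ neighbours at $\frp$ coincided. Either would give a non-central $\gamma\in B^\times$ of the kind considered above, which is impossible. So evaluation at representatives identifies $M$ with $\cO_K^Y$. In this basis, the entry of $T_\frp$ at a pair of neighbours is a root of unity.

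The $T_v$ are Hermitian matrices under every complex embedding of $K$, and hence so is $e$. Thus $e_{yy}=\sum_z|e_{yz}|^2$, and $e_{yy}$ is an algebraic integer with all conjugates in $[0,1]$. It follows that $e_{yy}\in\{0,1\}$ and that $e$ is diagonal. Since $e$ commutes with $T_\frp$, the function $y\mapsto e_{yy}$ takes equal values at neighbours. By strong approximation, it factors through the reduced norm map from $Y$ to the narrow class group modulo squares. So $e$ is multiplication by a function $\sum_\eta c_\eta\,\eta\circ\Nrd$, where $\eta$ runs over the characters of that group.

A non-zero eigenform $\varphi$ has no self-twist by such an $\eta\neq1$. Indeed, the field cut out by $\eta$ is split at $w_1$, whereas $\varphi$ is supercuspidal there. The functions $(\eta\circ\Nrd)\varphi$ therefore have different systems of eigenvalues, and are linearly independent. As $e\varphi$ is a multiple of $\varphi$, we get $c_\eta=0$ for $\eta\neq1$. So $e$ is a scalar.
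\end{proof}

The remaining work consists of congruences modulo large primes. We say that $p$ is \emph{good} for a pair $(f,\pi)$ if it satisfies the following conditions: $p\geq\max(7,4n+2)$; $p$ is unramified in $L$; both $\rho_f$ and $r_\iota(\pi)$ are Fontaine--Laffaille above $p$; and their tensor product has reduction irreducible on $G_{L(\zeta_p)}$. By Theorem \ref{thm_known}(4) and Lemma \ref{lem_irred}, a pair as in Theorem \ref{thm_tensor} has infinitely many good primes. They have density one if $r_\iota(\pi)$ is always irreducible.

By Theorem \ref{thm_known}(1), the automorphy of the pair is unaffected when either member is replaced by one congruent to it modulo a good prime. This requires that the new member be potentially diagonalizable and that the tensor product stay regular. It remains true after a base change.

\begin{lemma}\label{lem_prepare}
It suffices to prove Theorem \ref{thm_tensor} when $f$ is a weight two form and the following conditions hold.
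\begin{enumerate}
\item The representation $r_\iota(\pi)$ is strongly irreducible for every $p$ and $\iota$.
\item There are four distinct primes $\ell_1,\ell_2,t_1,t_2$ and places $u_i|\ell_i$ of $L$, such that inertia acts in the parameter of $\pi_{u_i}$ by $n$ distinct characters of order dividing $t_i$. The form $f$ is unramified above $\ell_1\ell_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a good prime $t_1$, and let $s$ be the corresponding representation of $\pi$. After a base change, $L/F$ is unramified at finite places, the places above $t_1$ and the ramified places of $\pi$ are split, and $\sbar$ and $\overline\epsilon$ are trivial locally above $t_1$. Choose three places of different residue characteristics, prime to $t_1$ and to the level of $f$, which split completely in the field cut out by $\sbar$ over $L(\zeta_{t_1})$.

We apply Theorem \ref{thm_known}(2). At two of these places we prescribe a Steinberg lift. At the third, $u_1$, we prescribe a sum of $n$ tame characters which are distinct on inertia and of order dividing $t_1$. Above $t_1$ we prescribe $\bigoplus_{i=0}^{n-1}\epsilon^{-iH}$, where $H\geq2$ exceeds the differences of the Hodge--Tate weights of $f$. At the other ramified places we keep $s$. We replace $\pi$ by the resulting form, which has strictly dominant weight.

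For every $p$, the semisimple representation $r_\iota(\pi)$ now has a regular unipotent element in its image. This gives condition 1. Next choose a good prime $t_2$ which splits in $L$. A second application of Theorem \ref{thm_known}(2) introduces $u_2$ and keeps the other local conditions.

Finally choose a large good prime $t_3$, for which the image of $\rb_f$ contains $\SL_2(\bbF_{t_3})$ \cite{Dim05}. Make a base change, unramified above $\ell_1\ell_2$, after which $\rb_f$ and $\overline\epsilon$ are trivial locally above $t_3$. Let $\psi$ be the Teichm\"uller lift of $\overline\epsilon\det\rb_f$. By Theorem \ref{thm_known}(3), $\rb_f$ has a modular lift of parallel weight 2 and determinant $\psi\epsilon^{-1}$, which is ordinary and crystalline above $t_3$ and unramified above $\ell_1\ell_2$. It is non-CM, and we replace $f$ by it. The character $\psi$ is totally even and unramified above $\ell_1\ell_2$, so a cyclic base change makes it trivial and preserves both conditions.
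\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_tensor}]
Let $(f,\pi)$ be as in Lemma \ref{lem_prepare}. All base changes below are unramified above $\ell_1\ell_2$. Choose an imaginary quadratic field not contained in $L$, and a weight two form $g$ with CM by this field, unramified above $\ell_1\ell_2$. (One can use the canonical Hecke characters of $\bbQ(\sqrt{-\ell})$ for a large prime $\ell\equiv3\bmod4$.) The representation $\rho_g\otimes r_\iota(\pi)$ is induced from a quadratic extension. It is irreducible because $r_\iota(\pi)$ is strongly irreducible. So $(g,\pi)$ is automorphic \cite{AC}. We shall move $f$ and $g$ into a single set $\cF$.

\medskip\noindent\emph{Step 1: a common level.}
Choose a prime $p_0$ which is good for both pairs. After a base change unramified above $p_0$, the mod $p_0$ representations $\rb_f$ and $\rb_g$ are unramified outside $p_0$. Let $S$ be the set of places above 2, 3 and the primes now ramified in $F$.

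Given an integer $b$, there are real abelian fields in which the primes below $S$ are unramified with residue degree divisible by $b$. By the Chebotarev density theorem, we can take such a field to be a compositum of cyclic fields of fixed degrees and arbitrarily large prime conductors. We take the compositum of $F$ with such a field, and then with a real quadratic field of large prime discriminant in which the primes below $S$ split. Still writing $S$ for the places above the old set, we can ensure the following.
\begin{itemize}
\item At each $v\in S$, both $\rb_f$ and $\rb_g$ are trivial, and so $q_v\equiv1\bmod p_0$.
\item Both $|S|$ and $[F:\bbQ]$ are even.
\item If $v\notin S$ has residue characteristic $\ell$ and ramification index $e_v$, then
\begin{equation}\label{eq_e}
2e_v<\ell-1.
\end{equation}
\end{itemize}
By Theorem \ref{thm_known}(3), we may replace $f$ and $g$ by congruent weight two forms which are unramified twists of Steinberg at $S$ and unramified elsewhere. Both are now non-CM, and $(g,\pi)$ is still automorphic.

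\medskip\noindent\emph{Step 2: two good dihedral places.}
Fix $\frp$ and $\cK$ as in Proposition \ref{prop_connected}. Choose a prime $p_1\equiv1\bmod4$, with $p_1>40n^2+1$, which is good for both pairs. By \cite{Dim05}, we can take it so large that each of $\rb_f,\rb_g$ has projective image $\PSL_2$ or $\PGL_2$ of a finite field of characteristic $p_1$.

Let $H$ be the image of $G_F$ in $\PGL_2(\overline\bbF_{p_1})^2\times\bbF_{p_1}^\times$ under $(\rb_f,\rb_g,\overline\epsilon)$. By Goursat's lemma, its commutator subgroup $H_0$ is the product of the two groups $\PSL_2$, or the graph of an isomorphism between them. If $\tau\in H$ has last coordinate $\sqrt{-1}$, then $\tau^2\in H_0\cdot(1,1,-1)$. So some product of squares in $H$ has the form $(a,a',-1)$, with $a$ and $a'$ of order two. Its lift to a product of squares in $G_F$ is trivial on every quadratic extension.

We can therefore find a place $w_1$ which splits in every field in $\cK$, such that $q_{w_1}\equiv-1\bmod p_1$ and Frobenius has trace zero in both $\rb_f$ and $\rb_g$. Both representations then have local lifts at $w_1$ of type $\xi_1\oplus\xi_1^{-1}$, for a fixed character $\xi_1$ of order $p_1$. By Theorem \ref{thm_known}(3), we may replace $f$ and $g$ by forms with this type at $w_1$, keeping their other local conditions.

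We repeat the construction with a new prime $p_2$ and a new place $w_2$. This time we require $w_2$ to split in every quadratic extension unramified outside $S\cup\{w_1\}\cup\infty$. Let $q_i$ be the residue characteristic of $w_i$. We choose $p_1,q_1,p_2,q_2$ distinct, prime to $S$ and $\frp$, and such that $L$ and $\pi$ are unramified above them. Now $f,g\in\cF$.

\medskip\noindent\emph{Step 3: moving through $\cF$.}
By Proposition \ref{prop_connected}, it remains to check the hypotheses of Theorem \ref{thm_lifting} for two members of $\cF$ which are congruent modulo a prime above an arbitrary $p$. Let $\rb$ be their common residual representation, and let $s=r_\iota(\pi)$.

For (c), the two forms are Steinberg exactly at $S$, which contains the places above 2. If $w_i|p$, then neither is potentially ordinary at $w_i$. At any other place $v|p$ outside $S$, both come from $p$-divisible groups, and $e_v<p-1$. By Raynaud's uniqueness theorem \cite{Ray74}, whether they are ordinary then depends only on $\rb|_{G_{F_v}}$.

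For (b), choose $j$ with $p\notin\{\ell_j,t_j\}$. Let $\sigma_0$ generate a pro-$t_j$ Sylow subgroup of inertia at a place above $u_j$. Then $\sbar(\sigma_0)$ has distinct eigenvalues. Also $\rb(\sigma_0)=1$, since inertia at this place acts unipotently for every member of $\cF$.

For (a), choose $i$ with $p\notin\{p_i,q_i\}$. The projective image of $\rb|_{G_{F_{w_i}}}$ is dihedral of order $2p_i$. By Dickson's classification, the projective image of $\rb$ is either dihedral, or is $\PSL_2(\bbF_q)$ or $\PGL_2(\bbF_q)$ with $q\geq p_i-1>40n^2$. In the latter cases, $\ker\sbar$ contains the conjugates of inertia at $w_i$. So its image contains a conjugate of $\SL_2(\bbF_q)$, as required.

Suppose instead that $\rb$ is induced from a quadratic extension $K/F$. Then $w_i$ is inert in $K$. The field $K$ is unramified at all finite places outside $S$ which do not divide $p$, since inertia there has image of odd order. It is also unramified at each $v|p$ outside $S\cup\{w_1,w_2\}$. For otherwise the ratio of the two characters of inertia at $v$ would be the quadratic character $\prod_k\omega_k^{(p-1)/2}$, where the $\omega_k$ are the fundamental characters of a suitable level. By \cite{Ray74} this ratio is $\prod_k\omega_k^{c_k}$ with $|c_k|\leq e_v$, which contradicts \eqref{eq_e}.

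If $p\neq q_2$, we conclude as follows. When $p\neq q_1$, the field $K$ is unramified outside $S\cup\infty$, so both $w_1$ and $w_2$ split in it. When $p=q_1$, we have $i=2$ and $K$ is unramified outside $S\cup\{w_1\}\cup\infty$, so $w_2$ splits in it. Either way we have a contradiction.

If $p=q_2$, then $i=1$ and $K$ is unramified outside $S\cup\{w_2\}\cup\infty$. Since $w_1$ splits in every quadratic extension unramified outside $S\cup\infty$, class field theory gives $a\in F^\times$ which is a square at $S\cup\infty$, and which has odd valuation exactly at $w_1$. The extension $F(\sqrt a)$ is unramified outside $w_1$, so $a$ is a square at $w_2$. The product formula for the quadratic character of $K/F$, evaluated at $a$, now shows that $w_1$ splits in $K$. This is again a contradiction.

So Theorem \ref{thm_lifting} applies to every link of a chain from $g$ to $f$, and $(f,\pi)$ is automorphic. This proves Theorem \ref{thm_tensor}, and with it Theorem \ref{thm_main}.
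\end{proof}

\end{document}
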